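\documentclass[preprint,sort&compress,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\mm}{\mathrm}
\newcommand{\ml}{\mathcal}
\newcommand{\ve}{\varepsilon}
\newcommand{\pw}{\partial_\omega}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sH}{\mathsf{H}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{concl}{Assertion}[section]
\newdefinition{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\begin{frontmatter}
\title{On Magnetic Inhibition Theory in Ideal Magnetohydrodynamic Fluids: The Sharp Stability Time in Periodic Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the incompressible magnetohydrodynamic (MHD) equations with neither viscosity nor resistivity in two- and three-dimensional periodic domains, under a mean magnetic field of intensity $m$ and Diophantine direction. The classical energy method gives an existence time that does not grow with $m$, whereas the heuristics of Iroshnikov and Kraichnan predict that the formation of small scales is delayed to times of order $m$. Motivated by the Lagrangian inhibition mechanism that Jiang--Jiang \cite{JJ} used for viscous fluids, we prove that every perturbation of size $R\ll m$ in a sufficiently high Sobolev norm generates a classical solution up to a time of order $mR^{-2}\ln(m/R)$. The solution keeps the size $R$, with a fixed loss of derivatives. On the same interval it is described by an explicit cubic system which conserves the energy of each Fourier mode. Finally, we show that this stability time is optimal, including the logarithm: for any prescribed loss of derivatives and all sufficiently high Sobolev indices, some perturbations of size one grow to size $m$ within a time of order $m\ln m$.
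\end{abstract}
\begin{keyword}
Ideal MHD fluids; large initial data; Alfv\'en waves; long-time existence; small divisors.
\MSC[2020] 35Q35\sep 76W05\sep 76E25.
\end{keyword}
\end{frontmatter}

\section{Introduction}

We consider an incompressible ideal magnetohydrodynamic (MHD) fluid in the periodic domain $\mathbb{T}^d$, where $\mathbb{T}:=\mathbb{R}/2\pi\mathbb{Z}$ and $d=2$ or $3$:
\begin{equation}\label{mhd}
\begin{cases}
v_t+v\cdot\nabla v+\nabla p=M\cdot\nabla M,\\
M_t+v\cdot\nabla M=M\cdot\nabla v,\\
\mm{div}\,v=\mm{div}\,M=0.
\end{cases}
\end{equation}
Here $v$ is the velocity, $M$ is the magnetic field in Alfv\'en units, and $p$ is the total pressure. The mean of $M$ is conserved. We denote it by $m\omega$, with $m>0$ and $|\omega|=1$, and write
\begin{equation}\label{data}
M=m\omega+b,\qquad (v,b)|_{t=0}=(v^0,b^0).
\end{equation}

In the linearized system, $v+b$ and $v-b$ are Alfv\'en waves moving in opposite directions with speed $m$. Iroshnikov \cite{Ir} and Kraichnan \cite{Kr} argued that this fast relative motion weakens their interaction. For a perturbation of size $R$ at unit length scale, their argument replaces the nonlinear time $1/R$ by the much longer time $m/R^2$. An inhibition of small scales was also seen in the periodic simulations of \cite{FPSM}.

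In the whole space, Bardos--Sulem--Sulem \cite{BSS} proved global existence for localized perturbations of a strong field. See \cite{CL,HXY,WZ} for results in weighted Sobolev spaces and \cite{CCJL,JRZ,LY} for recent developments. These works use the fact that localized waves eventually separate. Periodic waves never do, and what the physical argument suggests for them is, roughly, the following.

\begin{concl}\label{as}
If the initial perturbation has size $R\ll m$, then the periodic problem \eqref{mhd}--\eqref{data} has a smooth solution of size $R$ at least up to a time of order $m/R^2$.
\end{concl}

To our knowledge this has remained open in both dimensions. The local theory \cite{Sc} gives a time of order $1/R$, and the averaging theory of fast singular limits \cite{Scho} treats $m\to\infty$ on fixed time intervals. The improved planar lifespan of Cobb--Fanelli \cite{CF} concerns the opposite regime of weak fields.

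Assertion \ref{as} fails for some directions (see Remark \ref{rem1}). We assume the Diophantine condition: there are $\gamma>0$ and an integer $\tau\geqslant1$ such that
\begin{equation}\label{dio}
|\omega\cdot k|\geqslant\gamma|k|^{-\tau}\quad\mbox{for all }k\in\mathbb{Z}^d\setminus\{0\}.
\end{equation}
Almost every direction satisfies it with $\tau=d$. Chen--Zhang--Zhou \cite{CZZ} used this condition to construct small global solutions in the presence of viscosity or resistivity; see \cite{FGZ} for velocity damping.

The work closest to ours is that of Jiang--Jiang \cite{JJ} on viscous non-resistive fluids, later refined by Zhao \cite{Zh}. Their idea is the following. Let $\eta$ be the displacement of the fluid particles, labelled so that the field lines are straight. The magnetic energy controls $m\pw\eta$, where $\pw:=\omega\cdot\nabla$, and by \eqref{dio} the operator $\pw$ can be inverted with a loss of derivatives. Hence
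\begin{equation}\label{idea}
\nabla\eta=O(m^{-1})\quad\mbox{in lower-order norms},
\end{equation}
even when the velocity is large. They recover the lost derivatives by a multi-layer energy method based on viscous decay in time.

We apply \eqref{idea} to the ideal system, in which nothing decays. The main difficulty is then the highest-order estimate. A direct normal form transformation \cite{Sh} loses derivatives, both through the transport terms and through the small divisors; compare \cite{IP} for periodic water waves. We overcome this by writing the divergence-free part of $\eta$ as the solution of a semilinear wave equation without quadratic terms. Its cubic and quartic terms turn out to be derivatives along the Alfv\'en characteristics, up to acceptable errors, and this can be shown without applying $\pw^{-1}$ to the factor of highest frequency. We obtain the following results.
\begin{itemize}
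\item Assertion \ref{as} holds, with a fixed loss of derivatives, up to the longer time $mR^{-2}\ln(m/R)$.
\item Up to that time the interaction changes, to leading order, only the phases and polarizations of the waves.
\item The order $m\ln m$ of the stability time cannot be improved.
\end{itemize}

Several ingredients come from elsewhere. The absence of derivative loss in Lagrangian coordinates goes back to Ebin--Marsden \cite{EM}. The null structure of the Lagrangian MHD equations was used for local well-posedness at low regularity by Giardi \cite{Gi}, building on work of Zhang cited there. We straighten the initial field by the method of Arnold and Moser \cite{Ar,Mo}; see also \cite{FGMP}. Our instability proof combines the high-order approximation method of Grenier \cite{Gr} with a short-wave ansatz of ballooning type \cite{DG}. Formal expansions for two colliding Alfv\'en waves appear in \cite{HN}.

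Section \ref{sec2} contains the precise statements, Theorems \ref{thm1}--\ref{thm3}. They are proved in Sections \ref{sec3}--\ref{sec5}, respectively.

\section{Main results}\label{sec2}

\subsection{Reformulation in Lagrangian coordinates}\label{lag}

If $(v,M)$ solves \eqref{mhd}, then so does $m^{-1}(v,M)(t/m,x)$. This scaling turns the intensity $m$ into $1$, the size $R$ into
\[
\ve:=R/m,
\]
and the time $m/R^2$ into $\ve^{-2}$. The theorems are stated for general $m$, but \emph{in this subsection and in all proofs we take $m=1$}.

Let $\zeta^0=y+\eta^0$ be a diffeomorphism of $\mathbb{T}^d$ satisfying the frozen condition
\begin{equation}\label{frozen}
\pw\zeta^0=(\omega+b^0)\circ\zeta^0,\qquad \det\nabla\zeta^0=1,\qquad \int_{\mathbb{T}^d}\eta^0\,\mm{d}y=0,
\end{equation}
where $(\nabla\zeta)_{ij}=\partial_j\zeta_i$. Such a condition is assumed in \cite{JJ}. Here Proposition \ref{kam} will provide $\zeta^0$ for all our data.

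Define $\zeta=y+\eta$ by $\zeta_t=v(t,\zeta)$ and $\zeta|_{t=0}=\zeta^0$. Both $\pw\zeta$ and $M\circ\zeta$ solve $X_t=(\nabla v\circ\zeta)X$, so they agree at all times. With
\[
\partial_\pm:=\partial_t\pm\pw,\qquad \Box:=\partial_+\partial_-,\qquad z^\pm:=v\pm b,
\]
we therefore have
\begin{equation}\label{el}
\partial_\pm\eta=z^\pm\circ\zeta,\qquad \Box\eta=-(\nabla p)\circ\zeta.
\end{equation}
If $v^0$ has zero mean, then so does $\eta(t)$. Let $\PP$ be the orthogonal projection onto divergence-free fields of zero mean. Since $(\nabla\zeta)^{\mm{T}}\Box\eta=-\nabla(p\circ\zeta)$, we arrive at
\begin{equation}\label{lagsys}
\PP\big((I+\nabla\eta)^{\mm{T}}\Box\eta\big)=0,\qquad \det(I+\nabla\eta)=1.
\end{equation}

\subsection{Notations}

\begin{enumerate}
\item[(1)] Spaces and norms: we write $f=\sum_k\hat f(k)e^{\mm{i}k\cdot y}$ and $\|f\|_j^2:=\sum_k\max\{1,|k|\}^{2j}|\hat f(k)|^2$. All Sobolev indices are integers, and the norm of a tuple is the sum of the norms of its entries. We set
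\[
\underline{H}^j:=\{f\in H^j(\mathbb{T}^d)~|~\hat f(0)=0\},\qquad \underline{H}^j_\sigma:=\PP\underline{H}^j.
\]
\item[(2)] Functionals: for time-dependent fields $\xi$ and $h$,
\[
U^\pm:=\partial_\pm\xi,\qquad \ml{E}_j(h):=\|(\partial_+h,\partial_-h)\|_j+\ve\|h\|_j,\qquad \ml{E}_j:=\ml{E}_j(\xi).
\]
\item[(3)] Multipliers: $P_k$ is the orthogonal projection of $\mathbb{R}^d$ onto $k^\perp$. For a real divergence-free field $f$, we denote by $\sH[f]$ the Fourier multiplier given by the real symmetric matrices
\begin{equation}\label{H}
\sH_k[f]:=\frac12\sum_{l\neq0,-k}\frac{|k\cdot\hat f(l)|^2}{(\omega\cdot l)|k+l|^2}\,P_kl\otimes P_kl,\qquad k\neq0.
\end{equation}
Since $\sH_{-k}=-\sH_k$, the operator $\mm{i}\sH[f]$ preserves real fields.
\item[(4)] Constants: $c$ and $c_i$ are positive and depend only on $\omega$, $\gamma$, $\tau$ and the Sobolev indices involved. The $c_i$ are fixed, while $c$ is generic. We write $A\lesssim B$ for $A\leqslant cB$.
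\end{enumerate}

\subsection{Long-time existence of large perturbation solutions}

\begin{thm}\label{thm1}
Let $\omega$ satisfy \eqref{dio}, and let $s\geqslant6\tau+5$ and $r:=s-4\tau-2$. There are constants $c_1\in(0,1)$, $c_2$ and $c_3$ such that, if
\[
(v^0,b^0)\in\underline{H}^s_\sigma,\qquad \|(v^0,b^0)\|_s\leqslant R,\qquad 0<R\leqslant c_1m,
\]
then \eqref{mhd}--\eqref{data} has a unique solution $(v,b)\in C^0([0,T_m],\underline{H}^s_\sigma)$, where
\[
T_m:=c_2\frac{m}{R^2}\ln\frac{m}{R}.
\]
Moreover,
\begin{equation}\label{stab}
\|(v,b)(t)\|_r\leqslant c_3R\quad\mbox{for }0\leqslant t\leqslant T_m.
\end{equation}
\end{thm}

\begin{rem}
The number $R$ may be arbitrarily large, and no symmetry or topological condition is imposed on the data. A nonzero mean of $v^0$ can be removed by a Galilean transformation. For $m=1$ and data of size $\ve$, the theorem extends the lifespan from order $\ve^{-1}$ to order $\ve^{-2}\ln\ve^{-1}$. We have not optimized $s$ and $r$.
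\end{rem}

\begin{rem}\label{rem1}
Some condition on $\omega$ is needed. For $\omega=e_3$, the shear flow $v=(\sin x_2,0,\sin(x_1-t\sin x_2))$ of \cite{DM}, together with $b=0$, is a solution for every $m$. Its $H^1$-norm grows linearly at a rate independent of $m$.
\end{rem}

We now sketch the proof. The field $\xi:=\PP\eta$ determines $\eta$ and solves an equation of the form
\[
\Box\xi=N_3(\xi,U^+,U^-)+N_4(\xi,\xi,U^+,U^-)+\cdots,
\]
in which no operator loses derivatives. At the highest order, $U^\pm$ do not control $\xi$. The first term thus acts as a potential of size $\ve^2$, which could produce growth like $e^{c\ve t}$. Lemma \ref{key} excludes this. With $n:=s-\tau-2=r+3\tau$, we then derive three layers of estimates:
\[
\ml{E}_n\lesssim e^{c\ve^2t},\qquad \ml{E}_{n-\tau}\lesssim\ve e^{c\ve^2t},\qquad \|U^\pm(t)\|_r\leqslant\|U^\pm(0)\|_r+c\ve^2e^{c\ve^2t}.
\]
The highest-order energy is allowed to lose its smallness. The mechanism \eqref{idea} restores the factor $\ve$ in the middle layer. In the lowest layer we can afford a normal form that loses derivatives, and the symmetry of \eqref{H} gains another factor $\ve$. This last gain produces the logarithm.

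\subsection{Asymptotic behavior of nonlinear interactions}

\begin{thm}\label{thm2}
Let $(v,b)$ be the solution given by Theorem \ref{thm1}.
\begin{enumerate}
\item[(1)] The problem
\begin{equation}\label{limit}
\partial_TY^\pm=\pm\mm{i}\sH[Y^\mp]Y^\pm,\qquad Y^\pm|_{T=0}=v^0\pm b^0
\end{equation}
has a unique global solution in $\underline{H}^s_\sigma$, and each $|\hat Y^\pm(T,k)|$ is independent of $T$.
\item[(2)] There is a constant $c_4$ such that, for $0\leqslant t\leqslant T_m$,
\begin{equation}\label{err}
\|(v\pm b)(t)-Y^\pm(t/m,\cdot\pm m\omega t)\|_{r-1}\lesssim m^{-1}R^2e^{c_4R^2t/m}.
\end{equation}
\end{enumerate}
\end{thm}

\begin{rem}
Fix $R$ and decrease $c_2$ so that $c_2c_4\leqslant1/2$. Then the error is $O(m^{-1/2})$ on $[0,T_m]$. Hence the solution is close to linear Alfv\'en waves for $t=o(m)$, and its energy spectrum is asymptotically frozen on the whole interval $[0,T_m]$.
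\end{rem}

\subsection{Optimality of the stability time}

\begin{thm}\label{thm3}
Let $\omega$ satisfy \eqref{dio} and let $L\geqslant0$ be an integer. There is $s_L$ such that, for each $s\geqslant s_L$, the following holds with constants $c_5$ and $c_6$ independent of $m$. For every sufficiently large $m$ there are smooth data $(v^0,b^0)\in\underline{H}^s_\sigma$ and a time $t_m\leqslant c_5m\ln m$ such that the solution of \eqref{mhd}--\eqref{data} is smooth on $[0,t_m]$ and
\[
\|(v^0,b^0)\|_s\leqslant1,\qquad \|b(t_m)\|_{s-L}\geqslant c_6m.
\]
\end{thm}

\begin{rem}
Take $R=1$, $L=4\tau+2$ and $s$ large. By Theorems \ref{thm1} and \ref{thm3}, the longest time up to which $\|(v,b)\|_r\leqslant c_3$ holds for all data in the unit ball of $\underline{H}^s_\sigma$ lies between $c_2m\ln m$ and $c_5m\ln m$. Theorem \ref{thm3} asserts loss of stability only. We do not decide whether singularities form later.
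\end{rem}

\section{Proof of Theorem \ref{thm1}}\label{sec3}

We derive the energy estimates in Subsection \ref{s31}, combine them in Subsection \ref{s32}, and finish by a continuity argument in Subsection \ref{s33}.

\subsection{Energy estimates}\label{s31}

We call a $q$-linear operator $\ml{T}$ on fields of zero mean \emph{admissible} if its values have zero mean and, for $k\neq0$,
\[
\widehat{\ml{T}(f_1,\ldots,f_q)}(k)=\sum_{k_1+\cdots+k_q=k}\mathfrak{t}(k_1,\ldots,k_q)[\hat f_1(k_1),\ldots,\hat f_q(k_q)],
\]
where the multilinear symbol satisfies $|\mathfrak{t}|\leqslant C|k_1|\cdots|k_q|/|k|$. The least such $C$ is denoted by $|\ml{T}|$. If an admissible $\ml{T}'$ is substituted into one argument of $\ml{T}$, then the intermediate frequency cancels in this bound. The result is therefore admissible, with constant at most $|\ml{T}||\ml{T}'|$. Admissible operators commute with translations, so $\partial_\pm$ act on them by Leibniz's rule.

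We split $\ml{T}=\sum_{i=1}^q\ml{T}^{(i)}$, where the symbol of $\ml{T}^{(i)}$ is restricted to the set on which $i$ is the first index maximizing $|k_i|$.

\begin{lem}\label{basic}
The following inequalities hold.
\begin{enumerate}
\item[(1)] If $f$ has zero mean, then
\begin{equation}\label{poin}
\|\pw^{-1}f\|_j\leqslant\gamma^{-1}\|f\|_{j+\tau}.
\end{equation}
\item[(2)] There is an absolute constant $C_0$ such that, for admissible $\ml{T}$ and $j\geqslant1$,
\begin{equation}\label{multi}
\|\ml{T}^{(i)}(f_1,\ldots,f_q)\|_j\leqslant q^{j-1}C_0^{q-1}|\ml{T}|\,\|f_i\|_j\prod_{i'\neq i}\|f_{i'}\|_3.
\end{equation}
\item[(3)] If $j\geqslant3$ and $\|\eta\|_j$ is sufficiently small, then $\zeta=y+\eta$ is a diffeomorphism and
\begin{equation}\label{comp}
\|f\|_j\lesssim\|f\circ\zeta\|_j\lesssim\|f\|_j,\qquad \|f\circ\zeta-f\|_j\lesssim\|\eta\|_j\|f\|_{j+1}.
\end{equation}
\item[(4)] For real $f,g\in\underline{H}^{1+\tau}_\sigma$,
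\begin{equation}\label{Hlip}
\sup_k|\sH_k[f]-\sH_k[g]|\lesssim\|(f,g)\|_{1+\tau}\|f-g\|_{1+\tau}.
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from \eqref{dio}. On the support of $\ml{T}^{(i)}$ we have $|k|\leqslant q|k_i|$. Thus (2) follows from Young's convolution inequality and $\sum|k||\hat f(k)|\leqslant C_0\|f\|_3$. The first bounds in (3) are the standard composition estimates \cite{IKT}. They give the last one through $f\circ\zeta-f=\int_0^1\eta\cdot(\nabla f)(y+\varsigma\eta)\,\mm{d}\varsigma$. For (4), use \eqref{dio} and $|k\cdot\hat f(l)|=|(k+l)\cdot\hat f(l)|\leqslant|k+l||\hat f(l)|$.
\end{proof}

The next lemma eliminates the pressure and the volume constraint.

\begin{lem}\label{red}
There are $\delta>0$ and admissible $q$-linear operators $\Psi_q$, $N_q$ with $|\Psi_q|,|N_q|\leqslant c^q$, such that the series
\[
\Psi(\xi):=\xi+\sum_{q\geqslant2}\Psi_q(\xi,\ldots,\xi),\qquad \ml{N}(\xi):=\sum_{q\geqslant3}N_q(\xi,\ldots,\xi,\partial_+\xi,\partial_-\xi)
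\]
have the following properties for $\xi\in\underline{H}^3_\sigma$ with $\|\xi\|_3\leqslant\delta$.
\begin{enumerate}
\item[(1)] $\PP\Psi(\xi)=\xi$ and $\det(I+\nabla\Psi(\xi))=1$. Conversely, if $\eta\in\underline{H}^3$, $\|\eta\|_3\leqslant\delta$ and $\det(I+\nabla\eta)=1$, then $\eta=\Psi(\PP\eta)$.
\item[(2)] If $\xi$ depends on time and $\eta=\Psi(\xi)$, then
\begin{equation}\label{fact}
\PP\big((I+\nabla\eta)^{\mm{T}}\Box\eta\big)=\ml{J}(\xi)\big(\Box\xi-\ml{N}(\xi)\big).
\end{equation}
Here $\ml{J}(\xi)$ is an invertible linear operator on $\underline{H}^3_\sigma$. Both it and its inverse are power series in $\xi$ with admissible coefficients of at most geometric growth.
\item[(3)] The $N_q$ take divergence-free values, and for divergence-free $f$, $g$,
\begin{equation}\label{N3}
N_3(a,f,g)=-\PP\big((\nabla a)^{\mm{T}}\nabla\Delta^{-1}\mm{tr}(\nabla f\nabla g)\big).
\end{equation}
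\end{enumerate}
\end{lem}
\begin{proof}
The function $\det(I+\nabla\eta)-1$ has zero mean. Applying $\nabla\Delta^{-1}$ to it, we see that for $\eta\in\underline{H}^3$ the volume constraint is equivalent to
\begin{equation}\label{con}
\eta=\PP\eta+S_2(\eta,\eta)+S_3(\eta,\eta,\eta).
\end{equation}
Here $2S_2(f,g):=\nabla\Delta^{-1}(\mm{tr}(\nabla f\nabla g)-\mm{div}f\,\mm{div}g)$, while $S_3$ is the symmetric trilinear form of $-\nabla\Delta^{-1}\det\nabla\eta$ if $d=3$ and is zero if $d=2$. Both operators are admissible and take values in gradients.

Solve $\eta=\xi+S_2(\eta,\eta)+S_3(\eta,\eta,\eta)$ recursively in powers of $\xi$. This defines symmetric operators $\Psi_q$. By induction, $|\Psi_q|$ is at most the $q$-th Taylor coefficient of the analytic solution $X(x)$ of
\[
X=x+|S_2|X^2+|S_3|X^3,\qquad X(0)=0.
\]
Hence $|\Psi_q|\leqslant c^q$, and the series converges by \eqref{multi}. Small solutions of \eqref{con} with given $\PP\eta$ are unique, again by \eqref{multi}. This proves (1).

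Next put $\ml{G}(f,g):=\PP((\nabla f)^{\mm{T}}g)$. Since $\PP\nabla(f\cdot g)=0$, we have $\ml{G}(f,g)=-\ml{G}(g,f)$. Its symbol is thus bounded by $\min\{|k_1|,|k_2|\}\leqslant2|k_1||k_2|/|k_1+k_2|$, so $\ml{G}$ is admissible. The left side of \eqref{fact} equals $\Box\xi+\ml{G}(\eta,\Box\eta)$, and
\begin{equation}\label{boxeta}
\Box\eta=\Psi'(\xi)\Box\xi+\Psi''(\xi)[U^+,U^-].
\end{equation}
Therefore \eqref{fact} holds with
\[
\ml{J}(\xi)f:=f+\ml{G}(\Psi(\xi),\Psi'(\xi)f),\qquad \ml{N}(\xi):=-\ml{J}(\xi)^{-1}\ml{G}\big(\Psi(\xi),\Psi''(\xi)[U^+,U^-]\big).
\]
We expand $\ml{J}^{-1}$ in a Neumann series. Replacing every admissible operator by its constant gives scalar majorants with positive radius of convergence, whence the geometric bounds. The lowest term of $\ml{N}$ is $-\ml{G}(\xi,2S_2(U^+,U^-))$, which gives \eqref{N3}.
\end{proof}

Thus, while $\|\eta\|_3\leqslant\delta$, the system \eqref{lagsys} implies that $\xi=\PP\eta$ solves
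\begin{equation}\label{wave}
\Box\xi=\ml{N}(\xi).
\end{equation}
Summing \eqref{multi}, we get for $j\geqslant3$ and $\eta=\Psi(\xi)$
\begin{align}
&\|\eta\|_j\lesssim\|\xi\|_j,\qquad \|\partial_\pm\eta-U^\pm\|_j\lesssim\|(\xi,U^\pm)\|_3\|(\xi,U^\pm)\|_j,\label{tame1}\\
&\|\ml{N}(\xi)\|_j\lesssim\|(\xi,U^+,U^-)\|_3^2\,\|(\xi,U^+,U^-)\|_j.\label{tame2}
\end{align}

In the rest of this subsection, $\xi$ is a divergence-free field of zero mean such that, on some interval $[0,t_0]$,
\begin{equation}\label{W}
\|(U^+,U^-)\|_{3+\tau}\leqslant\Gamma\ve,\qquad \|\Box\xi\|_{3+\tau}\leqslant\Gamma\ve^3.
\end{equation}
Constants may depend on $\Gamma$, and $\ve$ is small. We define the two travelling parts of $\xi$ by $a^\pm:=\pm\frac12\pw^{-1}U^\pm$. Then
\[
\xi=a^++a^-,\qquad \partial_\mp a^\pm=\pm\tfrac12\pw^{-1}\Box\xi,\qquad \partial_\pm a^\pm=U^\pm-\partial_\pm a^\mp.
\]
Hence, by \eqref{poin},
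\begin{equation}\label{apm}
\|(\xi,a^\pm,U^\pm)\|_3\lesssim\ve,\qquad \|(\partial_\mp a^\pm,\ \partial_\pm a^\pm-U^\pm,\ \partial_\mp U^\pm)\|_3\lesssim\ve^3.
\end{equation}

The following estimate, which loses no derivative, is the core of the proof. Case (b) will be used in Section \ref{sec5}.

\begin{lem}\label{key}
Assume \eqref{W}, and let $h,\partial_\pm h,\Box h\in C^0([0,t_0],\underline{H}^j_\sigma)$. Suppose that either
\begin{enumerate}
\item[(a)] $j\geqslant3$, $h=\xi$ solves \eqref{wave}, and $F:=0$; or
\item[(b)] $j=3$ and $\Box h=\ml{N}'(\xi)h+F$, where $\ml{N}'(\xi)$ is the linearization of $\ml{N}$.
\end{enumerate}
There is $\Lambda\geqslant1$, depending only on $\omega,\gamma,\tau,\Gamma,j$, such that for $\ve\leqslant1/\Lambda$ the function $X:=\ml{E}_j(h)$ satisfies
\begin{align}
&X(t)\leqslant\Lambda\Big(X(0)+\ve\|h(t)\|_j+\int_0^t(\ve^2X+\|F\|_j)\,\mm{d}t'\Big),\label{key1}\\
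&X(t)\leqslant\Lambda(1+\ve t)e^{\Lambda\ve^2t}\Big(X(0)+\int_0^t\|F\|_j\,\mm{d}t'\Big).\label{key2}
\end{align}
\end{lem}
\begin{proof}
We write $f\approx g$ if $\|f-g\|_j\lesssim\ve^3X+\|F\|_j$ at each time.

(1) \emph{Structure of the equation.} In both cases,
\begin{equation}\label{struct}
\Box h\approx A_0(h,U^+,U^-)+A_+(\partial_+h,\xi,U^-)+A_-(\partial_-h,\xi,U^+)+A_1(h,\xi,U^+,U^-),
\end{equation}
where the $A$'s are translation-invariant multilinear maps, bounded from $H^j\times H^3\times\cdots\times H^3$ to $H^j$. Indeed, in case (a) we take
\begin{align*}
&A_0(h,f,g):=N_3^{(1)}(h,f,g),\qquad A_+(h,a,g):=N_3^{(2)}(a,h,g),\\
&A_-(h,a,f):=N_3^{(3)}(a,f,h),\qquad A_1(h,a,f,g):=N_4^{(1)}(h,a,f,g)+N_4^{(2)}(a,h,f,g).
\end{align*}
In case (b) we use the same formulas without superscripts. By \eqref{multi}, the omitted quartic terms are bounded by $c\ve^3\|(\partial_+h,\partial_-h)\|_j$. The sum of the terms with $q\geqslant5$ is bounded by $c\ve^4\|(h,\partial_+h,\partial_-h)\|_j$. Both bounds are at most $c\ve^3X$, which proves \eqref{struct}. In particular,
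\begin{equation}\label{boxh}
\|\Box h\|_j\lesssim\ve X+\|F\|_j.
\end{equation}

(2) \emph{Estimate of $\partial_\pm h$.} Leibniz's rule and \eqref{apm} give
\begin{equation}\label{A0}
\begin{aligned}
A_0(h,U^+,U^-)&\approx\partial_+A_0(h,a^+,U^-)-A_0(\partial_+h,a^+,U^-)\\
&\approx\partial_-A_0(h,U^+,a^-)-A_0(\partial_-h,U^+,a^-).
\end{aligned}
\end{equation}
The last term in each line, and the last three terms in \eqref{struct}, have norm at most $c\ve^2X$. Hence
\[
\big\|\partial_+\big(\partial_-h-A_0(h,a^+,U^-)\big)\big\|_j+\big\|\partial_-\big(\partial_+h-A_0(h,U^+,a^-)\big)\big\|_j\lesssim\ve^2X+\|F\|_j.
\]
The two corrections have norm at most $c\ve^2\|h\|_j\leqslant c\ve X$. Integrating along the characteristics yields \eqref{key1}.

(3) \emph{Estimate of $h$.} Using $\xi=a^++a^-$, \eqref{apm}, \eqref{boxh} and \eqref{A0}, we find
\begin{align*}
A_0(h,U^+,U^-)&\approx\partial_+A_0(h,a^+,U^-)-\partial_-A_0(\partial_+h,a^+,a^-),\\
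A_\pm(\partial_\pm h,\xi,U^\mp)&\approx\partial_\mp A_\pm(\partial_\pm h,a^\pm,a^\mp)+\partial_\pm A_\pm(h,a^\mp,U^\mp),\\
A_1(h,\xi,U^+,U^-)&\approx\partial_-A_1(h,a^+,U^+,a^-)+\partial_+A_1(h,a^-,a^+,U^-).
\end{align*}
To check these relations, expand the right sides. Every error term is of one of three kinds:
\begin{itemize}
\item it contains $\Box h$ and two factors of size $\ve$;
\item it contains $h$ or $\partial_\pm h$, a factor of size $\ve^3$, and at least one factor of size $\ve$;
\item it contains $\partial_\pm h$ and three factors of size $\ve$.
\end{itemize}
Each of them is $\approx0$. Consequently
\[
\Box h=\partial_+F_++\partial_-F_-+F_0,\qquad \|F_\pm\|_j\lesssim\ve X,\qquad \|F_0\|_j\lesssim\ve^3X+\|F\|_j.
\]
For the mode $k$, with $\varrho:=\omega\cdot k$, Duhamel's formula and an integration by parts give
\begin{align*}
\hat h(t)={}&\cos(\varrho t)\hat h(0)+\frac{\sin\varrho t}{\varrho}\big(\hat h_t-\hat F_+-\hat F_-\big)(0)\\
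&+\int_0^t\Big(e^{\mm{i}\varrho(t-t')}\hat F_++e^{-\mm{i}\varrho(t-t')}\hat F_-+\frac{\sin\varrho(t-t')}{\varrho}\hat F_0\Big)\mm{d}t'.
\end{align*}
Since $|\varrho^{-1}\sin\varrho t|\leqslant t$, we conclude that
\[
\ve\|h(t)\|_j\lesssim(1+\ve t)\Big(X(0)+\int_0^t\|F\|_j\,\mm{d}t'\Big)+\ve^2\int_0^t\big(1+\ve^2(t-t')\big)X\,\mm{d}t'.
\]
We insert this into \eqref{key1} and use $1+\ve^2(t-t')\leqslant e^{\ve^2(t-t')}$. Gronwall's lemma, applied to $e^{-\ve^2t}X$, gives \eqref{key2} after enlarging $\Lambda$.
\end{proof}

At the price of $2\tau$ derivatives we can identify the resonant interactions.

\begin{lem}\label{nf}
Let $\xi$ solve \eqref{wave} and satisfy \eqref{W}. There are fields $\ml{B}^\pm$ and $\ml{R}^\pm$ such that, for $j\geqslant3$,
\begin{align}
&\partial_\mp(U^\pm-\ml{B}^\pm)=\pm\mm{i}\sH[U^\mp](U^\pm-\ml{B}^\pm)+\ml{R}^\pm,\label{nfe}\\
&\|\ml{B}^\pm\|_j\lesssim\ve^2\ml{E}_{j+2\tau},\qquad \|\ml{R}^\pm\|_j\lesssim\ve^3\ml{E}_{j+2\tau}.\label{nfb}
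\end{align}
\end{lem}
\begin{proof}
We treat the upper signs. The lower ones follow on replacing $\omega$ by $-\omega$, since $N_3$ is symmetric in its last two arguments. By \eqref{poin} and \eqref{tame2},
\begin{equation}\label{high}
\|(\xi,a^\pm,U^\pm)\|_{j+\tau}\lesssim\ml{E}_{j+2\tau},\qquad \|(\partial_\mp a^\pm,\Box\xi)\|_{j+\tau}\lesssim\ve\ml{E}_{j+2\tau}.
\end{equation}
In the equation $\partial_-U^+=\ml{N}(\xi)$, the terms with $q\geqslant4$ therefore obey the bound required of $\ml{R}^+$. In the cubic term we write $\xi=a^++a^-$. First,
\[
N_3(a^+,U^+,U^-)=\partial_-N_3(a^+,U^+,\xi)-N_3(\partial_-a^+,U^+,\xi)-N_3(a^+,\Box\xi,\xi).
\]

Next, let $N^{\mm{res}}$ be the part of $N_3$ with $k_1+k_3=0$. Let $\tilde N$ be obtained by dividing the symbol of $N_3-N^{\mm{res}}$ by $-2\mm{i}\omega\cdot(k_1+k_3)$. By \eqref{dio}, $\tilde N$ satisfies \eqref{multi} with $\|f_i\|_{j+\tau}$ in place of $\|f_i\|_j$, up to a constant. Using $\partial_-=\partial_+-2\pw$ in the first and third arguments, we get
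\begin{align*}
(N_3-N^{\mm{res}})(a^-,U^+,U^-)={}&\partial_-\tilde N(a^-,U^+,U^-)-\tilde N(\partial_+a^-,U^+,U^-)\\
&-\tilde N(a^-,\Box\xi,U^-)-\tilde N(a^-,U^+,\Box\xi).
\end{align*}

Finally, by \eqref{N3}, the $k$-th Fourier coefficient of $N^{\mm{res}}(a^-,U^+,U^-)$ is
\[
-\sum_{l\neq0,-k}\frac{(k\cdot\hat a^-(-l))\,(k\cdot\hat U^-(l))\,(l\cdot\hat U^+(k))}{|k+l|^2}\,P_kl.
\]
Since $\hat a^-(-l)=\overline{\hat U^-(l)}/(2\mm{i}\omega\cdot l)$, this equals $\mm{i}\sH_k[U^-]\hat U^+(k)$.

Set $\ml{B}^+:=N_3(a^+,U^+,\xi)+\tilde N(a^-,U^+,U^-)$. Collect the remaining terms, together with $\mm{i}\sH[U^-]\ml{B}^+$, in $\ml{R}^+$. Then \eqref{nfe} holds, and \eqref{nfb} follows from \eqref{multi}, \eqref{Hlip}, \eqref{apm} and \eqref{high}.
\end{proof}

\subsection{Stability estimates}\label{s32}

Recall that $n=r+3\tau$ and $r\geqslant3+2\tau$. Let $\xi$ solve \eqref{wave} on $[0,t_0]$, and assume that, for a fixed $c_0$,
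\begin{equation}\label{apriori}
\ml{E}_n(0)\leqslant c_0\ve,\qquad \sup_{0\leqslant t\leqslant t_0}\|(U^+,U^-)\|_r\leqslant2c_0\ve.
\end{equation}
By \eqref{poin} we have $\|\xi\|_{3+\tau}\lesssim\ve$. Thus \eqref{tame2} gives \eqref{W}, and \eqref{key2} yields the highest-order estimate
\begin{equation}\label{top}
\ml{E}_n(t)\lesssim(\ve+\ve^2t)e^{\Lambda\ve^2t}\lesssim e^{c\ve^2t}.
\end{equation}

By \eqref{poin} again, $\|\xi\|_{n-\tau}\lesssim\ml{E}_n$. Hence \eqref{key1} with $j=n-\tau$ gives
\[
\ml{E}_{n-\tau}(t)\lesssim\ve e^{c\ve^2t}+\ve^2\int_0^t\ml{E}_{n-\tau}\,\mm{d}t'.
\]
Gronwall's lemma provides a constant $c_*\geqslant1$ such that
\begin{equation}\label{mid}
\|\xi(t)\|_r\lesssim\ml{E}_{n-\tau}(t)\lesssim\ve e^{c_*\ve^2t}.
\end{equation}

Since $r+2\tau=n-\tau$, Lemma \ref{nf} now gives
\begin{equation}\label{BR}
\|\ml{B}^\pm\|_r\lesssim\ve^3e^{c_*\ve^2t},\qquad \|\ml{R}^\pm\|_r\lesssim\ve^4e^{c_*\ve^2t}.
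\end{equation}
The operators $\pw$ and $\mm{i}\sH[U^\mp]$ are skew-Hermitian on each Fourier mode. Therefore \eqref{nfe} implies the lowest-order estimate
\begin{equation}\label{low}
\|(U^+,U^-)(t)\|_r\leqslant c_0\ve+c\ve^2e^{c_*\ve^2t}.
\end{equation}

\subsection{Proof of Theorem \ref{thm1}}\label{s33}

We need the classical local theory \cite{Sc,CKS} and a straightening result.

\begin{pro}\label{loc}
For $s\geqslant3$ and $(v^0,b^0)\in\underline{H}^s_\sigma$, the problem \eqref{mhd}--\eqref{data} has a unique maximal solution $(v,b)\in C^0([0,T^{\max}),\underline{H}^s_\sigma)$. If $T^{\max}<\infty$, then $\|(v,b)(t)\|_3$ is unbounded as $t\to T^{\max}$.
\end{pro}

The second result is a volume-preserving form of the Arnold--Moser theorem. We include a proof because we need the linear Sobolev bound.

\begin{pro}\label{kam}
For each $j\geqslant4$ there is $\delta_j>0$ with the following property. If $b\in\underline{H}^{j+\tau+2}_\sigma$ and $\|b\|_{j+\tau+2}\leqslant\delta_j$, then there is exactly one $C^1$-diffeomorphism $\zeta=y+\eta$, with $\eta$ periodic and of zero mean, such that $\pw\zeta=(\omega+b)\circ\zeta$. It satisfies $\det\nabla\zeta=1$ and $\|\eta\|_j\lesssim\|b\|_{j+\tau+2}$.
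\end{pro}
\begin{proof}
Put $j':=j+\tau+2$. Let $w$ be a smooth divergence-free field with $\|w\|_{j+1}\leqslant1$, and let $\Phi_\varsigma$, $0\leqslant\varsigma\leqslant1$, be its flow. The pull-back $f_\varsigma:=\Phi_\varsigma^*f=(\nabla\Phi_\varsigma)^{-1}f\circ\Phi_\varsigma$ solves
\[
\partial_\varsigma f_\varsigma=[w,f_\varsigma]:=w\cdot\nabla f_\varsigma-f_\varsigma\cdot\nabla w.
\]
Thus $\Phi_\varsigma^*$ preserves $\underline{H}^j_\sigma$, and the usual transport estimates give
\[
\|f_\varsigma\|_j\lesssim\|f\|_j,\qquad \|f_\varsigma\|_{j'}\lesssim\|f\|_{j'}+\|w\|_{j'+1}\|f\|_j.
\]

Let $b^\flat$ be the part of $b$ with frequencies $|k|\leqslant\varrho$, where $\varrho\geqslant1$ and $\varrho^{\tau+1}\|b\|_j\leqslant\gamma$. Take $w:=\pw^{-1}b^\flat$. Since $[w,\omega]=-b^\flat$, we have $\Phi_1^*(\omega+b)=\omega+\tilde b$, with
\[
\tilde b=\Phi_1^*b-\int_0^1\Phi_\varsigma^*b^\flat\,\mm{d}\varsigma=\Phi_1^*(b-b^\flat)+\int_0^1\varsigma\,\Phi_\varsigma^*[w,b^\flat]\,\mm{d}\varsigma.
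\]
The two expressions give, respectively, for some constant $Q\geqslant2$,
\[
\|\tilde b\|_{j'}\leqslant Q\|b\|_{j'},\qquad \|\tilde b\|_j\leqslant Q\big(\varrho^{-\tau-2}\|b\|_{j'}+\varrho^{\tau+1}\|b\|_j^2\big).
\]
We iterate this step, starting from $b_0=b$ and using $\varrho=Q^i$ at step $i$. If $\alpha:=\|b\|_{j'}$ is small, induction shows that every step is allowed and that
\[
\|b_i\|_{j'}\leqslant Q^i\alpha,\qquad \|b_i\|_j\leqslant2Q^{\tau+2}Q^{-i(\tau+1)}\alpha,\qquad \|w_i\|_j\lesssim Q^{-i}\alpha.
\]

Let $\Phi^i_\varsigma$ be the flow of $w_i$, and set $\zeta_0:=y$ and $\zeta_{i+1}:=\zeta_i\circ\Phi^i_1$. These maps preserve volume and satisfy $(\omega+b)\circ\zeta_i=\nabla\zeta_i(\omega+b_i)$. The function $\chi:=\zeta_i\circ\Phi^i_\varsigma-y$ solves $\partial_\varsigma\chi=w_i+w_i\cdot\nabla\chi$. Hence its mean is constant and $\partial_\varsigma\|\chi\|_j\lesssim\|w_i\|_j(1+\|\chi\|_j)$. It follows that $\zeta_i-y$ has zero mean, is bounded by $c\alpha$ in $H^j$, and converges in $H^{j-1}\subset C^1$. Its limit is the required $\eta$.

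If $\tilde\zeta$ is another such map, then $\pw(\tilde\zeta^{-1}\circ\zeta-y)=0$. By \eqref{dio}, $\tilde\zeta^{-1}\circ\zeta$ is a translation, and the zero-mean condition makes it the identity.
\end{proof}

Now let $\|(v^0,b^0)\|_s\leqslant\ve$. Proposition \ref{kam} with $j=n$ gives $\zeta^0$ satisfying \eqref{frozen} and $\|\eta^0\|_n\lesssim\ve$. Define $\eta$ on $[0,T^{\max})$ as in Subsection \ref{lag}. Since $s>n+1$, the standard regularity of flows and \eqref{el} show that $\eta$ and its derivatives of order at most two in $\partial_\pm$ are continuous with values in $H^n$. By \eqref{el} and \eqref{comp}, $\xi=\PP\eta$ satisfies $\ml{E}_n(0)\leqslant c_0\ve$ for some $c_0$.

Set $c_2:=1/(2c_*)$, so that $e^{c_*\ve^2t}\leqslant\ve^{-1/2}$ for $t\leqslant t_\ve:=c_2\ve^{-2}\ln\ve^{-1}$. Suppose that \eqref{apriori} and $\|\eta\|_3\leqslant\delta$ hold on $[0,t_0]$, where $t_0\leqslant t_\ve$ and $t_0<T^{\max}$. This is true for small $t_0>0$. For sufficiently small $\ve$, the estimates \eqref{low}, \eqref{poin} and \eqref{tame1} improve the two bounds to
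\[
\|(U^+,U^-)\|_r\leqslant\tfrac32c_0\ve,\qquad \|\eta\|_3\leqslant c\ve\leqslant\delta/2.
\]
Moreover, \eqref{mid} and \eqref{tame1} give $\|\eta\|_r\lesssim\ve^{1/2}$ and $\|\partial_\pm\eta\|_r\lesssim\ve$. By \eqref{el} and \eqref{comp}, $\|(v,b)\|_r\lesssim\ve$ on $[0,t_0]$.

Continuity and Proposition \ref{loc} now show that $T^{\max}>t_\ve$ and that all these estimates hold on $[0,t_\ve]$. Undoing the scaling proves Theorem \ref{thm1}. \qed

\section{Proof of Theorem \ref{thm2}}\label{sec4}

By \eqref{Hlip}, the system \eqref{limit} is an ordinary differential equation in $\underline{H}^s_\sigma\times\underline{H}^s_\sigma$ whose right side is Lipschitz on bounded sets. The matrices $\sH_k$ are real and symmetric, so every $|\hat Y^\pm(k)|$ is conserved. The solution is therefore global, which proves (1).

For (2) we again take $m=1$ and $R=\ve$. This is consistent with \eqref{limit}, which is invariant under $Y\mapsto m^{-1}Y(T/m^2)$. Put $\tilde Y^\pm(t,y):=Y^\pm(t,y\pm\omega t)$. Since $\sH[f]$ does not change when $f$ is translated,
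\[
\partial_\mp\tilde Y^\pm=\pm\mm{i}\sH[\tilde Y^\mp]\tilde Y^\pm,\qquad \|\tilde Y^\pm\|_s\leqslant\ve.
\]
By \eqref{nfe}, the errors $Y_{\mm{d}}^\pm:=U^\pm-\ml{B}^\pm-\tilde Y^\pm$ satisfy
\[
\partial_\mp Y_{\mm{d}}^\pm=\pm\mm{i}\sH[U^\mp]Y_{\mm{d}}^\pm\pm\mm{i}\big(\sH[U^\mp]-\sH[\tilde Y^\mp]\big)\tilde Y^\pm+\ml{R}^\pm.
\]
On the other hand, \eqref{el}, \eqref{stab}, \eqref{comp}, \eqref{tame1} and \eqref{mid} yield
\begin{equation}\label{zU}
\|z^\pm-U^\pm\|_{r-1}\lesssim\ve(\ve+\|\xi\|_r)\lesssim\ve^2e^{c_*\ve^2t}.
\end{equation}
In particular $\|Y^\pm_{\mm{d}}(0)\|_{r-1}\lesssim\ve^2$. Using \eqref{Hlip} and \eqref{BR}, we obtain
\[
\|(Y_{\mm{d}}^+,Y_{\mm{d}}^-)(t)\|_{r-1}\lesssim\ve^2e^{c_*\ve^2t}+\ve^2\int_0^t\|(Y_{\mm{d}}^+,Y_{\mm{d}}^-)\|_{r-1}\,\mm{d}t'.
\]
Gronwall's lemma, \eqref{BR} and \eqref{zU} give $\|z^\pm-\tilde Y^\pm\|_{r-1}\lesssim\ve^2e^{c_4\ve^2t}$, which is \eqref{err}. \qed

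\section{Proof of Theorem \ref{thm3}}\label{sec5}

We show that two crossing Alfv\'en waves of amplitude $\ve$ amplify certain short waves at a rate of order $\ve^2$. The theorem reduces to the following planar statement.

\begin{pro}\label{inst}
Let $d=2$ and $m=1$. Assume \eqref{dio} and $6\kappa^2>1$, where $\kappa:=\omega_1\omega_2$. Given $L$, there is $s_L$ such that, for $s\geqslant s_L$ and all sufficiently small $\ve$, there is a smooth solution $(v,b)$ of zero mean on an interval $[0,t_*]$ with
\[
\|(v^0,b^0)\|_s\lesssim\ve,\qquad t_*\lesssim\ve^{-2}\ln\ve^{-1},\qquad \|b(t_*)\|_{s-L}\gtrsim1.
\]
\end{pro}

To deduce Theorem \ref{thm3}, let $\omega$ be any Diophantine direction and put $\omega_{\mm{h}}:=(\omega_1,\omega_2)$. Rational directions are dense, so there is an integer matrix $A$, a multiple of a rotation, such that $A\omega_{\mm{h}}=\varrho\omega'$ with $\varrho>0$, $|\omega'|=1$ and $\omega'$ close to the diagonal. Then $6(\omega_1'\omega_2')^2>1$, and $\omega'$ is Diophantine.

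If $(v,M)$ is a planar solution with mean field $\omega'$, then $\varrho A^{-1}(v,M)(\varrho t,Ax)$ is one with mean field $\omega_{\mm{h}}$. The Sobolev norms of the perturbation change by fixed factors. When $d=3$, we extend this solution independently of $x_3$, with $v_3=0$ and $M_3=\omega_3$. It remains to take $\ve$ to be a small fixed multiple of $1/m$ and to undo the scaling of Subsection \ref{lag}.

We now prove Proposition \ref{inst}. The first two subsections construct formal power series in $\ve$, and the third passes to an exact solution.

\subsection{Two crossing waves}

Let $\theta_1:=y_1+\omega_1t$, $\theta_2:=y_2-\omega_2t$ and $T:=\ve^2t$. On functions of $(T,\theta)$,
\[
\partial_\pm=D_\pm+\ve^2\partial_T,\qquad D_+:=2\omega_1\partial_{\theta_1},\qquad D_-:=-2\omega_2\partial_{\theta_2}.
\]
Let $\mathscr{P}$ denote the scalar or vector polynomials in $T$, $e^{\pm\mm{i}\theta_1}$, $e^{\pm\mm{i}\theta_2}$. Admissible operators preserve $\mathscr{P}$. We denote by $\pi_0$, $\pi_1$, $\pi_2$, $\pi_{12}$ the projections onto the Fourier modes which depend on neither angle, only on $\theta_1$, only on $\theta_2$, and on both, respectively. Then $D_+D_-$ is invertible on $\pi_{12}\mathscr{P}$, and $D_++D_-$ is invertible on $(\pi_1+\pi_2)\mathscr{P}$.

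We shall use the following fact, which is proved by splitting $B$ into its nilpotent and invertible parts.
\begin{itemize}
\item[(P)] If $B$ is a constant square matrix and $F(T)$ is a polynomial, then $\partial_Tf=Bf+F$ has a polynomial solution.
\end{itemize}

\begin{lem}\label{bg}
Equation \eqref{wave} has a formal solution $\sum_{j\geqslant1}\ve^j\xi^{(j)}$, whose coefficients are real divergence-free elements of $\mathscr{P}$ of zero mean, with
\[
\xi^{(1)}=\Big(\frac{\cos\theta_2}{2\omega_2},\,-\frac{\cos\theta_1}{2\omega_1}\Big).
\]
\end{lem}
\begin{proof}
We have $D_+\xi^{(1)}=(0,\sin\theta_1)$, $D_-\xi^{(1)}=(\sin\theta_2,0)$ and
\begin{equation}\label{S2}
2S_2(D_+\xi^{(1)},D_-\xi^{(1)})=-\tfrac12\nabla(\cos\theta_1\cos\theta_2).
\end{equation}
The orders $\ve$ and $\ve^2$ of \eqref{wave} hold if $\pi_{12}\xi^{(2)}=0$. By \eqref{N3}, $N_3(\xi^{(1)},D_+\xi^{(1)},D_-\xi^{(1)})$ is the image under $\PP$ of a field whose components are multiples of $\sin2\theta_1\sin\theta_2$ and $\sin\theta_1\sin2\theta_2$. It therefore lies in $\pi_{12}\mathscr{P}$, and the order $\ve^3$ is solved by choosing $\pi_{12}\xi^{(3)}$.

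For $j\geqslant2$, the order $\ve^{j+2}$ reads
\begin{equation}\label{rec}
D_+D_-\xi^{(j+2)}+(D_++D_-)\partial_T\xi^{(j)}=\ml{K}\xi^{(j)}+F_j.
\end{equation}
Here $\ml{K}$ is the derivative of $f\mapsto N_3(f,D_+f,D_-f)$ at $\xi^{(1)}$, and $F_j\in\mathscr{P}$ depends only on $\xi^{(1)},\ldots,\xi^{(j-1)}$. At this stage $\pi_{12}\xi^{(j)}$ is already known. Applying $\pi_1+\pi_2$ gives a linear differential equation in $T$, with constant coefficients, for $(\pi_1+\pi_2)\xi^{(j)}$.

This equation reduces to finite dimensions. Indeed, let $a,f,g\in(\pi_1+\pi_2)\mathscr{P}$. In $\pi_1N_3(a,D_+f,D_-g)$ the frequencies of $a$ and $g$ must cancel, so only frequencies of $f$ occur. Likewise only frequencies of $g$ occur in $\pi_2N_3(a,D_+f,D_-g)$. Thus, for each $\ell\geqslant1$, the operator $(\pi_1+\pi_2)\ml{K}$ preserves the elements of $(\pi_1+\pi_2)\mathscr{P}$ of trigonometric degree at most $\ell$. Hence (P) provides $(\pi_1+\pi_2)\xi^{(j)}$. The $\pi_{12}$-part of \eqref{rec} then determines $\pi_{12}\xi^{(j+2)}$.
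\end{proof}

\subsection{An unstable short wave}

Write $\{f,g\}:=\partial_1f\partial_2g-\partial_2f\partial_1g$. For $\zeta=y+\eta$ define
\begin{align*}
&E(\zeta):=\sum_{i=1}^2\{\zeta_i,\Box\eta_i\}=-\mm{curl}\big((\nabla\zeta)^{\mm{T}}\Box\eta\big),\\
&\ml{L}_\zeta g:=\sum_{i=1}^2\big\{\zeta_i,\ \{\zeta_i,\Box g\}+\{\partial_+\eta_i,\partial_-g\}+\{\partial_-\eta_i,\partial_+g\}\big\}.
\end{align*}
Suppose that $\det\nabla\zeta=\{\zeta_1,\zeta_2\}=1$. For periodic $g$, the variation $\{\zeta,g\}$ has zero mean, and by Jacobi's identity it satisfies the linearized volume constraint. Leibniz's rule and Jacobi's identity also give
\begin{equation}\label{jac}
E'(\zeta)\{\zeta,g\}=\{E(\zeta),g\}+\ml{L}_\zeta g.
\end{equation}

We choose a large frequency almost perpendicular to $\omega$. By Dirichlet's theorem there is $K_0\in\mathbb{Z}^2\setminus\{0\}$ with $|K_0|\lesssim\ve^{-11}$ and $|\omega\cdot K_0|\leqslant\ve^{11}$. Put $K:=\lceil2\ve^{-5}\rceil K_0$, $\omega^\perp:=(-\omega_2,\omega_1)$ and $K_\perp:=\omega^\perp\cdot K$. For small $\ve$,
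\begin{equation}\label{K}
\ve^{-5}\leqslant|K|\leqslant\ve^{-17},\qquad \omega\cdot K=\ve^5\mu,\qquad K_\perp^{-1}=\ve^5\nu,\qquad |\mu|,|\nu|\leqslant1.
\end{equation}
In the formal construction we regard $\mu$ and $\nu$ as independent parameters. Direct computation gives
\begin{align*}
&\{f,e^{\mm{i}K\cdot y}G\}=\mm{i}K_\perp e^{\mm{i}K\cdot y}\big(G\pw f-\ve^{10}\mu\nu\,G\,\omega^\perp\cdot\nabla f-\mm{i}\ve^5\nu\{f,G\}\big),\\
&\partial_\pm(e^{\mm{i}K\cdot y}G)=e^{\mm{i}K\cdot y}(\partial_\pm\pm\mm{i}\ve^5\mu)G.
\end{align*}

Let $\eta$ be the image under $\Psi$ of the series in Lemma \ref{bg}, and put
\[
\beta:=|\omega+\pw\eta|,\qquad V:=\Box\beta/\beta,\qquad \phi:=\beta G.
\]
Both $\beta$ and $V$ are formal series with coefficients in $\mathscr{P}$. Since
\[
\beta^2\Box G+\beta\partial_+\beta\,\partial_-G+\beta\partial_-\beta\,\partial_+G=\beta(\Box\phi-V\phi),
\]
we obtain
\begin{equation}\label{amp}
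\ml{L}_\zeta(e^{\mm{i}K\cdot y}G)=-K_\perp^2e^{\mm{i}K\cdot y}\beta\big(\Box\phi-V\phi+\ve^5\ml{L}_1\phi\big).
\end{equation}
Here $\ml{L}_1$ is a power series in $\ve$ of differential operators in $(T,\theta)$, whose coefficients lie in $\mathscr{P}$ and depend polynomially on $\mu,\nu$.

\begin{lem}\label{mode}
Let $\lambda:=\sqrt{(6\kappa^2-1)/32}$. There is a formal series
\[
G=e^{\lambda T}\Big(1+\sum_{j\geqslant1}\ve^jG^{(j)}\Big),
\]
with $G^{(j)}\in\mathscr{P}$ polynomial in $\mu,\nu$, such that $\Box\phi-V\phi+\ve^5\ml{L}_1\phi=0$ for $\phi=\beta G$.
\end{lem}
\begin{proof}
(1) \emph{The potential.} We have $\beta=1+\ve(f_1+f_2)+O(\ve^2)$, where
\[
f_1:=\tfrac12\omega_2\sin\theta_1,\qquad f_2:=-\tfrac12\omega_1\sin\theta_2.
\]
The chain rule gives
\[
\Box\beta=\omega\cdot\pw\Box\eta+(\omega^\perp\cdot\pw\partial_+\eta)(\omega^\perp\cdot\pw\partial_-\eta)+O(\ve^3).
\]
By \eqref{boxeta} and \eqref{S2}, it follows that $V=\sum_{j\geqslant2}\ve^jV_j$, with
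\[
V_2=(\tfrac12-\kappa^2)\cos\theta_1\cos\theta_2-\kappa\sin\theta_1\sin\theta_2.
\]
Applying $\pi_0$ to $\Box\beta=V\beta$ at order $\ve^3$, we also find $\pi_0V_3=0$.

(2) \emph{The leading system.} We look for
\[
\phi=\phi_0+\ve(\phi_1+\phi_2)+\ve^2\phi_{12},
\]
where each $\phi_a$ is a power series in $\ve$ with values in the range of $\pi_a$. Apply $\ve^{-2}\pi_{12}$, $\ve^{-3}\pi_1$, $\ve^{-3}\pi_2$ and $\ve^{-4}\pi_0$ to the equation. Since $V_2=\pi_{12}V_2$ and $\pi_0V_3=0$, no negative power of $\ve$ appears. Up to terms carrying a factor $\ve$, the result is
\begin{equation}\label{lead}
\begin{cases}
D_+D_-\phi_{12}=V_2\phi_0,\\
D_+\partial_T\phi_1=\pi_1(V_2\phi_2+V_3\phi_0),\\
D_-\partial_T\phi_2=\pi_2(V_2\phi_1+V_3\phi_0),\\
\partial_T^2\phi_0=\pi_0\big(V_2\phi_{12}+V_3(\phi_1+\phi_2)+V_4\phi_0\big).
\end{cases}
\end{equation}

We need not compute $V_3$ and $V_4$. The series $\beta$ itself solves $\Box\beta=V\beta$, so \eqref{lead} has the stationary solution $(\phi_0,\phi_1,\phi_2,\phi_{12})=(1,f_1,f_2,f_{12})$, where $f_{12}:=(D_+D_-)^{-1}V_2$. In particular, $\pi_1V_3=-\pi_1(V_2f_2)$ and $\pi_2V_3=-\pi_2(V_2f_1)$. In the unknowns $\phi_0$ and $\psi_a:=\phi_a-f_a\phi_0$, $a\in\{1,2,12\}$, the system becomes
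\begin{equation}\label{lead2}
\begin{cases}
D_+D_-\psi_{12}=0,\\
D_+\partial_T(\psi_1+f_1\phi_0)=\pi_1(V_2\psi_2),\\
D_-\partial_T(\psi_2+f_2\phi_0)=\pi_2(V_2\psi_1),\\
\partial_T^2\phi_0=\pi_0\big(V_2(\psi_{12}-f_2\psi_1-f_1\psi_2)\big).
\end{cases}
\end{equation}

(3) \emph{The growing solution.} Take $\phi_0=e^{\lambda T}$, $\psi_{12}=0$ and
\[
\psi_1=\frac{\lambda}{\kappa}e^{\lambda T}\Big(\cos\theta_1-\frac{4\lambda}{\omega_1}\sin\theta_1\Big),\qquad \psi_2=\frac{\lambda}{\kappa}e^{\lambda T}\Big(\cos\theta_2+\frac{4\lambda}{\omega_2}\sin\theta_2\Big).
\]
Both sides of the last equation in \eqref{lead2} equal $\lambda^2e^{\lambda T}$. In the second and third equations the sine terms agree identically. The cosine terms agree because
\[
\kappa^2-8\lambda^2=\tfrac12(\tfrac12-\kappa^2).
\]

(4) \emph{Higher orders.} Each further order of $\ve$ leads to \eqref{lead2} with known sources in $e^{\lambda T}\mathscr{P}$, lying in the ranges of the respective projections. The first equation determines $\psi_{12}$. The operators $\pi_1V_2\pi_2$ and $\pi_2V_2\pi_1$ take values in trigonometric polynomials of degree one. The other three equations therefore form a finite-dimensional system with constant coefficients for $(\psi_1,\psi_2,\phi_0,\partial_T\phi_0)$. After factoring out $e^{\lambda T}$, we solve it by (P), separately for each monomial in $\mu,\nu$. Finally we set $G:=\phi/\beta$.
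\end{proof}

\subsection{Proof of Proposition \ref{inst}}

Define $\alpha$, $T_*$, $t_*$ and $J$ by
\begin{equation}\label{par}
\alpha:=\ve|K|^{-s-1},\qquad e^{\lambda T_*}=|K|^{L+\tau+3},\qquad t_*:=\ve^{-2}T_*,\qquad J:=34s+36.
\end{equation}
By \eqref{K}, $T_*\lesssim\ln\ve^{-1}$ and $\ve^J\leqslant\alpha^2$. From now on $0\leqslant t\leqslant t_*$, and $\ve$ is small depending on $s$ and $L$.

(1) \emph{The approximate solution.} Let $\bar\xi$ and $\bar G$ be the sums of the terms of order at most $J$ in Lemmas \ref{bg} and \ref{mode}. Put
\[
\bar\zeta:=y+\Psi(\bar\xi),\quad g:=\mm{Re}(e^{\mm{i}K\cdot y}\bar G),\quad Z:=\PP\{\bar\zeta,g\},\quad \ml{F}(\xi):=\Box\xi-\ml{N}(\xi).
\]
Every fixed element of $\mathscr{P}$ is $O(\ve^{-1/2})$ on our interval. By \eqref{multi}, the terms with $q>J$ in $\Psi(\bar\xi)$ and $\ml{N}(\bar\xi)$ sum to $O(\ve^{J+1})$. Hence, together with any fixed number of derivatives in $(t,y)$,
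\begin{equation}\label{trunc}
\bar\xi=\ve\xi^{(1)}+O(\ve^{3/2}),\qquad e^{-\lambda T}\bar G=1+O(\ve^{1/2}),\qquad \ml{F}(\bar\xi)=O(\ve^J).
\end{equation}
For the same reasons, \eqref{amp} and Lemma \ref{mode} give $e^{-\mm{i}K\cdot y}\ml{L}_{\bar\zeta}(e^{\mm{i}K\cdot y}\bar G)=O(|K|^2\ve^Je^{\lambda T})$ in this sense. Also $E(\bar\zeta)=O(\ve^J)$ by \eqref{fact}. Using \eqref{jac} and $|\omega\cdot K|\leqslant1$, we obtain
\begin{equation}\label{Zb}
\|E'(\bar\zeta)\{\bar\zeta,g\}\|_2\lesssim\ve^J|K|^4e^{\lambda T},\qquad \|(Z,\partial_+Z,\partial_-Z)\|_j\lesssim|K|^{j+1}e^{\lambda T}.
\end{equation}

The field $\{\bar\zeta,g\}$ solves the linearization of \eqref{con}, so it equals $\Psi'(\bar\xi)Z$. Differentiate \eqref{fact} at $\bar\xi$ in the direction $Z$. The left side becomes a divergence-free field of zero mean with curl $-E'(\bar\zeta)\{\bar\zeta,g\}$. The right side becomes $\ml{J}(\bar\xi)\ml{F}'(\bar\xi)Z+(\ml{J}'(\bar\xi)Z)\ml{F}(\bar\xi)$. Therefore
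\begin{equation}\label{res}
\|\ml{F}'(\bar\xi)Z\|_3\lesssim\ve^JW,\qquad\mbox{where }W:=|K|^4e^{\lambda T_*}=|K|^{L+\tau+7}.
\end{equation}

By \eqref{trunc} and \eqref{tame2}, for small $\ve$ the field $\bar\xi$ satisfies \eqref{W} with a constant $\Gamma$ determined by $\xi^{(1)}$. Thus the constant $\Lambda$ in case (b) of Lemma \ref{key} is \emph{independent of $s$ and $L$}. We may therefore define
\begin{equation}\label{sL}
s_L:=2(L+\tau+7)+(L+\tau+3)\Lambda/\lambda.
\end{equation}
For $s\geqslant s_L$ we have, in particular, $\alpha W\leqslant\ve$.

(2) \emph{The exact solution.} Let $\xi^{\mm{a}}:=\bar\xi+\alpha Z$. Define $\zeta^0:=y+\Psi(\xi^{\mm{a}}(0))$ and
\[
v^0\pm b^0:=\big(\partial_\pm\Psi(\xi^{\mm{a}})\big)\big|_{t=0}\circ(\zeta^0)^{-1}.
\]
These fields are smooth and have zero mean. They are divergence-free, as one sees by applying $\partial_\pm$ to $\det(I+\nabla\Psi(\xi^{\mm{a}}))=1$. The condition \eqref{frozen} holds by construction. By \eqref{comp}, \eqref{tame1} and \eqref{Zb},
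\[
\|(v^0,b^0)\|_s\lesssim\ve+\alpha|K|^{s+1}\lesssim\ve.
\]

Let $(v,b)$ be the corresponding solution and $\eta$ its displacement. Put $\xi:=\PP\eta$ and $h:=\xi-\xi^{\mm{a}}$, so that $h=h_t=0$ at $t=0$. Suppose that, on an interval $[0,t_0]\subset[0,t_*]$, the solution exists and
\begin{equation}\label{boot}
\|\eta\|_3\leqslant\delta,\qquad \|(h,\partial_+h,\partial_-h)\|_3\leqslant\alpha.
\end{equation}
Then $\ml{F}(\bar\xi+\alpha Z+h)=0$. The map $\ml{N}$ is an analytic function of $(\xi,U^+,U^-)$ near the origin of $(H^3)^3$. Taylor's formula, \eqref{trunc} and \eqref{res} thus give
\[
\|\Box h-\ml{N}'(\bar\xi)h\|_3\lesssim\ve^J+\alpha\ve^JW+\alpha^2W^2\lesssim\alpha^2W^2.
\]
We apply \eqref{key2}. Since $\ve^{-1}(1+\ve t_*)t_*\leqslant\ve^{-5}\leqslant|K|$, we obtain
\[
\|(h,\partial_+h,\partial_-h)\|_3\lesssim|K|e^{\Lambda T_*}\alpha^2W^2=\ve\alpha|K|^{s_L-s}\leqslant\ve\alpha.
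\]
Moreover, $\|\eta\|_3+\|(v,b)\|_3\lesssim\ve$ by \eqref{tame1}, \eqref{el} and \eqref{comp}. So both bounds in \eqref{boot} improve. By continuity and Proposition \ref{loc}, the solution is smooth on $[0,t_*]$ and satisfies \eqref{boot} there.

(3) \emph{Growth of the magnetic field.} By \eqref{trunc},
\[
\{\bar\zeta,g\}=e^{\lambda T}\big((-K_2,K_1)\sin(K\cdot y)+O(\ve^{1/2}|K|)\big)
\]
uniformly in $y$. Hence $|\hat Z(t_*,K)|\geqslant|K|e^{\lambda T_*}/4$. The trigonometric degree of $\bar\xi$ is bounded independently of $\ve$, so $\bar\xi$ has no mode $K$. With $j:=s-L-\tau-2\geqslant4$, it follows from \eqref{par} and \eqref{boot} that
\begin{equation}\label{grow}
\|\eta(t_*)\|_j\geqslant|K|^j|\hat\xi(t_*,K)|\geqslant\alpha|K|^j\big(\tfrac14|K|e^{\lambda T_*}-1\big)\geqslant\tfrac18\ve|K|\geqslant\tfrac18\ve^{-4}.
\end{equation}

On the other hand, $\pw\zeta(t_*)=(\omega+b(t_*))\circ\zeta(t_*)$, and $\eta(t_*)$ has zero mean. If $\|b(t_*)\|_{s-L}\leqslant\delta_j$, the uniqueness and the bound in Proposition \ref{kam} would give $\|\eta(t_*)\|_j\lesssim1$. This contradicts \eqref{grow} for small $\ve$. Therefore $\|b(t_*)\|_{s-L}>\delta_j$, which proves Proposition \ref{inst} and Theorem \ref{thm3}. \qed

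\end{document}
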